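# Stable processes and heavy-tailed random walks in cones: universality and the Weyl chamber

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random walks and Lévy processes conditioned to stay in a cone when the scaling limit is an arbitrary strictly α-stable process. We prove regular variation of the survival probability, construct the harmonic function, and obtain the conditional invariance principles. For α<2 these results hold throughout the domain of attraction if and only if the survival exponent is less than 1. This is the case whenever the Lévy measure charges the cone. We also solve the Weyl chamber problem for any number d of independent particles, which gives a stable analogue of Dyson's Brownian motion started from the origin. Its survival exponent is d−o(d), against d(d−1)/4 for Brownian particles.

## 1. Introduction

### 1.1 Previous results

For the isotropic stable process in a cone, Bañuelos and Bogdan [2] constructed the homogeneous harmonic function, and Bogdan, Palmowski and Wang [5] obtained the Yaglom limit. Kyprianou, Rivero and Satitkanitkul [16] constructed the conditioned process and its entrance from the apex. They point to the stable analogue of Brownian motion in a Weyl chamber as an outstanding problem.

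Armstrong et al. [1] extended the Yaglom limit to a class of isotropic unimodal Lévy processes. They list as open the anisotropic case, "even for processes with independent components", and the corresponding universality classes. Leżaj [17] treated stable processes whose spectral measure has a density bounded above and below. These works rest on the boundary Harnack principle, which is not available for general spectral measures.

For random walks with finite variance there is the theory of Denisov and Wachtel [10, 11], and for ordered walks see [12, 13, 14]. With infinite variance, half-spaces reduce to classical fluctuation theory. Beyond that, the best result I know is due to Cygan, Denisov, Palmowski and Wachtel [8]. It requires an isotropic limit, α≠1, a circular cone, and a step density within $O((1+|y|)^{-d-\alpha-\varepsilon})$ of the stable density.

### 1.2 Setting

Let $Z$ be a strictly α-stable Lévy process in $\mathbb R^d$, $0<\alpha\le2$, with Lévy measure ν. We assume only that $Z_1$ is not carried by an affine hyperplane. Let $S$ be a random walk (with $S_t=S_{\lfloor t\rfloor}$) or a Lévy process that is *attracted to* $Z$, meaning $S_n/b_n\Rightarrow Z_1$ for some $b_n>0$. Write $P_x$ and $\mathbf P_x$ for the laws of $S$ and $Z$ started at $x$.

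Let $K\ne\mathbb R^d$ be a nonempty open cone, and let τ be the exit time from $K$. We assume throughout:

**(C)** There is an open convex cone Γ with $K+\Gamma\subset K$ and $\mathbf P_0(Z_1\in\Gamma)>0$.

For convex $K$ this says only that $\mathbf P_0(Z_1\in K)>0$. If α≥1 or $Z$ is symmetric, (C) holds for every cone that is the epigraph of a Lipschitz function. This includes all convex cones and all circular cones.

The *survival exponent* is
$$\theta=\liminf_{t\to\infty}\frac{-\log \mathbf P_x(\tau>t)}{\log t}.$$
Let $K_+$ be the set of $x\in K$ such that, for every $R$, some integer $n$ has $P_x(\tau>n,\ \operatorname{dist}(S_n,\partial K)>R)>0$. We show in Section 2 that θ is finite and independent of $x\in K$, and that $K_+$ contains all points of $K$ far enough from $\partial K$. For $S=Z$ we have $K_+=K$.

Put $a_x(n)=P_x(\tau>n)$, fix $x_0\in K_+$, and let $a=a_{x_0}$.

**Definition.** $S$ satisfies the *cone limit theorem* if the following hold.

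1. The sequence $a(n)$ is regularly varying with index $-\theta$.
2. For every $x\in K$ the limit $V(x)=\lim_n a_x(n)/a(n)$ exists and is finite. It is positive exactly on $K_+$, and $V(x)=E_x[V(S_t);\tau>t]$. For $x\in K_+$, the laws $P_x(\cdot\mid\tau>n)$ converge in total variation on each $\mathcal F_t$ to the Doob transform $P_x^\uparrow$ by $V$.
3. For $x\in K_+$, the law of $(S_{nt}/b_n)_{t\le1}$ under $P_x(\cdot\mid\tau>n)$ converges in $D[0,1]$ to a law $\mathbf m$, the *meander*. Its paths start at $0$ and lie in $K$ on $(0,1]$.
4. We have $a(n)V(b_ny)\to M(y)$ locally uniformly in $K$, where $M$ is continuous, positive and homogeneous of degree αθ. For $x\in K_+$, the law of $(S_{nt}/b_n)_{t\ge0}$ under $P_x^\uparrow$ converges in $D[0,\infty)$ to a law $\mathbf P_0^\uparrow$.
5. The limits $\mathbf m$, $M$ and $\mathbf P_0^\uparrow$ depend only on $(Z,K)$. Statements 1–4 also hold for $Z$, and $\mathbf P_x(\tau>t)\sim M(x)t^{-\theta}$.

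### 1.3 Results

**Theorem 1 (universality).**

(a) If $E_0|S_1|^p<\infty$ for some $p>\alpha\theta$, then $S$ satisfies the cone limit theorem.

(b) If $\nu(K)>0$, then $\theta<1$.

(c) Let α<2. Every $S$ attracted to $Z$ satisfies the cone limit theorem if and only if $\theta<1$.

Thus when $\nu(K)>0$, no density, symmetry, aperiodicity or rate of convergence is needed.

**Theorem 2 (Weyl chamber).** Let α<2, $d\ge2$ and $K=K_d=\{x_1<\dots<x_d\}$. Suppose the coordinates of $S$ are independent copies of a walk or Lévy process attracted to a one-dimensional strictly α-stable process. Then $S$ satisfies the cone limit theorem. With $\theta_1=0$, the exponents satisfy
$$\theta_d<\theta_{d-1}+1,\qquad \lim_{d\to\infty}\theta_d/d=1 .$$

Classically $\theta_2=1/2$, and splitting the particles into pairs gives $\theta_d\ge\lfloor d/2\rfloor/2$. So for $d\ge4$, Theorem 1(c) shows that attraction to $Z$ alone would not suffice in Theorem 2.

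**Theorem 3 (entrance from the apex).** Suppose that $\nu(K)>0$, or that $(Z,K)$ is as in Theorem 2. As $x\to0$ in $K$, in any manner,
$$\frac{\mathbf P_x(\tau>1)}{M(x)}\to1,\qquad \mathbf P_x(\cdot\mid\tau>1)\Rightarrow\mathbf m,\qquad \mathbf P_x^\uparrow\Rightarrow\mathbf P_0^\uparrow .$$

We do not identify the slowly varying factor in $a(n)$. It need not converge even on a half-line, while [8, 10, 11] show that it does under their stronger hypotheses. Also, [1, 5, 16, 17] allow some cones not covered by (C).

### 1.4 Method

We view the process on a logarithmic time scale, as in [17], and use a Lyapunov function in the spirit of quasi-stationarity theory [7]. Monotonicity in the order defined by Γ replaces both the Harnack inequality and any smoothness of the steps.

The link between doubling of $a(n)$ and repulsion from the boundary appears in [15]. Estimate (5.1) below is of a type familiar from proofs of boundary Harnack principles. The role of a jump of an extreme particle in the Weyl chamber was identified in [13] for walks with finite variance. Linear growth of the exponent was found in [3] for the related model of ordered running maxima.

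## 2. Preliminaries

The letters $c,C$ denote positive constants that may change from line to line. We use the following standard facts.

- $Z_1$ has a bounded density [18].
- The sequence $b_n$ may be taken increasing and is regularly varying with index $1/\alpha$, so Potter's bounds apply [4].
- $(S_{nt}/b_n)_t\Rightarrow Z$ in the Skorokhod topology [20].
- If $p<\alpha$, or if $\alpha=2$ and $E_0|S_1|^p<\infty$, then
$$\sup_n E_0\sup_{t\le n}|S_t/b_n|^p<\infty. \tag{2.1}$$
For $p<\alpha$ this follows from convergence of moments [9] and Etemadi's maximal inequality. For $p\ge2=\alpha$ it follows from the inequalities of Doob and Marcinkiewicz–Zygmund.

Let $\Sigma=\mathbb R^d$ if α≥1. If α<1, let Σ be the closed convex cone generated by $\operatorname{supp}\nu$. In both cases $Z_1\in\Sigma$ under $\mathbf P_0$, since for α<1 the process is the sum of its jumps. The next lemma is a case of the support theorem for Lévy processes (cf. [19]).

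**Lemma 2.1.** For $v\in\Sigma$ and $t,\varepsilon>0$, we have $\mathbf P_0(\sup_{u\le t}|Z_u-uv|<\varepsilon)>0$.

*Proof.* The case α=2 is classical. Otherwise write $Z_u=N_u+J_u+u\beta_\eta$, where $J$ sums the jumps longer than η and $N$ is the independent compensated sum of the others. As η→0, $N\to0$ uniformly on $[0,t]$ in probability.

Let $\Sigma_0$ be the closed convex cone generated by $\operatorname{supp}\nu$. For $w\in\Sigma_0$, the process $J$ stays within $3d\eta$ of $u\mapsto uw$ with positive probability. Indeed, approximate $w$ by a positive combination of at most $d$ directions in $\operatorname{supp}\nu$, and prescribe regularly spaced jumps of length about $2\eta$ in those directions. It remains to choose $w$.

- If α<1, then $\beta_\eta\to0$. Take $w=v$.
- If α=1, the spectral measure has mean zero and spans $\mathbb R^d$, so $\Sigma_0=\mathbb R^d$. Take $w=v-\beta_\eta$.
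- If α>1, then $-\beta_\eta=\eta^{1-\alpha}\int_{|y|>1}y\,\nu(dy)$, and the integral is interior to $\Sigma_0$. So $w=v-\beta_\eta\in\Sigma_0$ for small η. ∎

Replace Γ by $\Gamma\cap\operatorname{int}\Sigma$, which preserves (C). Note that $\Gamma\subset K$ and $K+\bar\Gamma\subset K$. Fix $e$ with $\bar B(e,1)\subset\Gamma$.

Write $x\preceq y$ if $y-x\in\bar\Gamma$. The word "increasing" refers to this order. If $|x|\le r$, then $-re\preceq x\preceq re$. The function
$$h(x)=\sup\{r:x-re\in K\}$$
is finite, increasing and homogeneous, and $h(x+re)=h(x)+r$. Hence it is 1-Lipschitz. Also $K=\{h>0\}$, and on $K$ the function $h$ is comparable to the distance to $\partial K$.

**Lemma 2.2.** Let $x\in K$ and $t>0$.

(a) $\mathbf P_x(\tau>t,Z_t\in U)>0$ for every open $U$ that meets $x+\Gamma$.

(b) The map $x\mapsto\mathbf P_x(\tau>t,Z_t\in\cdot)$ is continuous on $K$ in total variation.

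(c) Let $x_n/b_n\to x$ and $t_n\to t$. The $P_{x_n}$-law of $(S_{nt_nu}/b_n)_{u\le1}$, restricted to $\{\tau>nt_n\}$, converges weakly to the $\mathbf P_x$-law of $(Z_{tu})_{u\le 1}$, restricted to $\{\tau>t\}$.

*Proof.* Part (a) follows from Lemma 2.1.

For (b), let $p_u$ be the density of $Z_u$. For every $u\le t$, the distance between the measures at $x$ and $y$ is at most
$$\mathbf P_x(\tau\le u)+\mathbf P_y(\tau\le u)+\|p_u(\cdot-x)-p_u(\cdot-y)\|_1 .$$
Let $y\to x$ and then $u\to0$.

For (c), the functional $I=\inf_{u\le t}h(Z_u)$ is Skorokhod continuous, so it suffices to show $\mathbf P_x(I=0)=0$. Translating a path by $re$ adds $r$ to $I$. By Fubini, the claim holds for almost every starting point. Since $Z_\varepsilon$ has a density, the infimum over $[\varepsilon,t]$ is almost surely nonzero. The infimum over $[0,\varepsilon]$ is positive with probability tending to 1 as ε→0. ∎

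For integers $1\le m\le n$ and real $T\ge1$, define sub-Markov kernels and measures on $K$ by
$$Q_{m,n}f(y)=E_{b_my}[f(S_{n-m}/b_n);\tau>n-m],$$
$$Q_Tf(y)=\mathbf E_y[f(T^{-1/\alpha}Z_{T-1});\tau>T-1],\qquad \mu_n^x=P_x(\tau>n,\ S_n/b_n\in\cdot).$$
Then $Q_{l,m}Q_{m,n}=Q_{l,n}$, $Q_TQ_{T'}=Q_{TT'}$ and $\mu^x_mQ_{m,n}=\mu^x_n$. All these kernels preserve nonnegative increasing functions. By Lemma 2.2(c),
$$Q_{m,n}(y_m,\cdot)\Rightarrow Q_T(y,\cdot)\quad\text{if } m\to\infty,\ n/m\to T>1,\ y_m\to y\in K. \tag{2.2}$$

**Lemma 2.3.**

(a) For compact $H\subset K$ and $R>0$, there is $c>0$ such that $Q_{m,n}(y,Re+\Gamma)\ge c$ for $y\in H$, large $m$, and $2m\le n\le3m$.

(b) $\displaystyle\lim_{\delta\to0}\limsup_{m\to\infty}\ \sup_{n\ge2m,\ y\in K}Q_{m,n}(y,\{h\le\delta\})=0$.

(c) There is $R_0$ such that, from any $z$ with $h(z)>R_0$, the killed process $S$ reaches every set $Re+\Gamma$ at some integer time with positive probability.

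*Proof.* Part (a) follows from (2.2), Lemma 2.2(a) and compactness.

For (b), $S_{n-m}/b_n$ is within Prokhorov distance $o(1)$ of $rZ_1$ for some $r\in[2^{-1/\alpha},1]$. So the supremum is at most $o(1)+\sup_{z,r}\mathbf P_0(|h(z+rZ_1)|\le2\delta)$. The set $\{|h(z+\cdot)|\le2\delta\}$ meets each line parallel to $e$ in length $4\delta|e|$. Its volume inside a fixed ball is therefore $O(\delta)$, uniformly in $z$. Now use the bounded density.

For (c), apply (a) to the cone Γ in place of $K$, and iterate. For a fixed large $m$ and every $k$, the process started at $b_me$ can reach $b_{2^km}e+\Gamma$ without leaving Γ. If $h(z)>b_m$, translate this path by $z-b_me\in K$. ∎

Part (c) gives $K_+\supset\{h>R_0\}$. Iterating $Q_2(e,e+\Gamma)>0$ gives $\theta<\infty$. Finally, for $x\in K$,
$$c\,\mathbf P_e(\tau>t)\le\mathbf P_x(\tau>t)\le\mathbf P_{|x|e}(\tau>t),$$
so by scaling θ does not depend on $x$.

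## 3. A Lyapunov criterion and a priori bounds

Theorems 1(a) and 2 will follow from a single criterion.

**(L)** There are $\gamma>\theta$, $A<\infty$ and a continuous $F:\mathbb R^d\to[1,\infty)$ such that $F(y)\to\infty$ as $|y|\to\infty$, $F(ry)\le AF(y)$ for $0\le r\le2$, and
$$Q_{m,n}F\le A(m/n)^\gamma F+A\quad\text{on }K,\qquad 1\le m\le n .$$

**Theorem 4.** Condition (L) implies the cone limit theorem.

We assume (L) in Sections 3 and 4. It gives $\mu_n^x(F)<\infty$ for all $x$ and $n$. By (2.2) and Fatou's lemma, $Z$ also satisfies (L), with the same $F$ and with $b_n=n^{1/\alpha}$. For $x\in K_+$ put $\bar\mu_n^x=\mu_n^x/a_x(n)$.

**Proposition 3.1.** Let $\theta/\gamma<s<1$, $W=F^s$ and $x\in K_+$.

(a) We have $\sup_n\bar\mu_n^x(W)<\infty$ and $a_x(n)\le Ca_x(2n)$. The family $(\bar\mu_n^x)_n$ is tight in $K$.

(b) $Q_{m,n}W\le C\,\dfrac{a_x(n)}{a_x(m)}\,W$ for all $1\le m\le n$.

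(c) If $z\in K\setminus K_+$, then $a_z(n)=o(a_x(n))$.

*Proof.* Within this proof we drop the index $x$. Fix $\theta<\theta'<\gamma'<s\gamma$ and an integer $L\ge2$ with $2A^sL^{\gamma'-s\gamma}\le1$. The threshold $m_0$ below will be enlarged finitely many times.

*Step 1: contraction outside a compact set.* We claim that there are a compact $H\subset K$ containing $e$ and an $m_0$ such that
$$Q_{m,n}(W1_{H^c})\le(m/n)^{\gamma'}W\qquad(m\ge m_0,\ L\le n/m\le L^2). \tag{3.1}$$
By Hölder's inequality and (L), the left side at $y$ is at most
$$A^s(m/n)^{s\gamma}W(y)+A^sQ_{m,n}(y,H^c)^{1-s}.$$
So it suffices that $Q_{m,n}(y,H^c)^{1-s}\le L^{-2s\gamma}W(y)$. This is automatic if $F(y)\ge L^{2\gamma}$. The remaining $y$ form a bounded set. For them it holds with $H=\{z:h(z)\ge\delta,\ |z|\le R\}$, δ small and $R$ large, by Lemma 2.3(b) and (2.1). This proves (3.1).

If $n\ge Lm$, there is a *chain* of integers $m=n_0<\dots<n_k=n$ with consecutive ratios in $[L,L^2]$. Let $m\ge m_0$, let ρ be a measure on $K$, and put $\rho_j=\rho Q_{m,n_j}$. By (3.1),
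$$\rho_{j+1}(W)\le(n_j/n_{j+1})^{\gamma'}\rho_j(W)+C\rho_{j+1}(H).$$
Hence
$$\rho_k(W)\le(m/n)^{\gamma'}\rho(W)+C\sum_{j=1}^k(n_j/n)^{\gamma'}\rho_j(H). \tag{3.2}$$
Since $W1_{H^c}$ is lower semicontinuous, (3.1) passes to the limit kernel $Q_L$. So (3.2) also holds for $Z$, with $n_j=L^j$.

*Step 2: a lower bound.* Suppose that $Q_{L^j}(e,H)=O(L^{-j\theta'})$. Then (3.2) for $Z$ would give $\mathbf P_e(\tau>t)=O(t^{-\theta'})$, contradicting $\theta<\theta'$. So $L^{j\theta'}Q_{L^j}(e,H)$ is unbounded.

By Lemma 2.2, $\inf_HQ_2(\cdot,e+\Gamma)>0$. Hence some integer $T=2L^j$ satisfies $Q_T(e,e+\Gamma)>T^{-\theta'}$. By (2.2) and monotonicity,
$$Q_{m,Tm}(y,e+\Gamma)\ge T^{-\theta'}\qquad(y\in e+\Gamma,\ m\ge m_0).$$
Enter $e+\Gamma$ using Lemma 2.3(a), and then iterate this inequality. We obtain $Q_{m,n}1\ge c(m/n)^{\theta'}$ on $H$ for $n\ge m\ge m_0$. Therefore
$$\mu_m(H)\le C(n/m)^{\theta'}a(n)\quad(n\ge m\ge m_0),\qquad a(n)\ge cn^{-\theta'}. \tag{3.3}$$
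The second bound uses $x\in K_+$ and Lemma 2.3(c) to reach $b_{m_0}e+\Gamma$.

*Step 3: proof of (a) and (c).* Apply (3.2) to $\rho=\mu_{m_0}$ and a chain from $m_0$ to $m$, and insert (3.3). The sum is geometric because $\gamma'>\theta'$. We get
$$a(m)\le\mu_m(W)\le C(n/m)^{\theta'}a(n),\qquad 1\le m\le n. \tag{3.4}$$
For $m<Lm_0$ this follows directly from $a(n)\ge cn^{-\theta'}$.

Taking $n=m$ and $n=2m$ gives the two bounds in (a). Moreover,
$$\mu_n(h\le\delta)\le a(\lfloor n/2\rfloor)\sup_yQ_{\lfloor n/2\rfloor,n}(y,\{h\le\delta\}).$$
Together with Lemma 2.3(b) and the bound on $\bar\mu_n(W)$, this gives tightness in $K$.

If $z\notin K_+$, then $\mu_m^z(H)=0$ for large $m$. So (3.2) gives $a_z(n)=O(n^{-\gamma'})$, which proves (c).

*Step 4: proof of (b).* Choose $R$ with $y\preceq Re$ for all $y\in H$. Tightness at time $\lfloor m/2\rfloor$ and Lemma 2.3(a) give $\mu_m(Re+\Gamma)\ge ca(m)$ for $m\ge m_0$. Now $a(n)=\mu_m(Q_{m,n}1)$ and $Q_{m,n}1$ is increasing. It follows that
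$$Q_{m,n}1\le Ca(n)/a(m)\quad\text{on }H.$$

Let $y\in K$, $m\ge m_0$ and $n\ge Lm$, and take a chain from $m$ to $n$. By (3.1), the probability of surviving and lying outside $H$ at steps $1,\dots,j$ of the chain is at most $(m/n_j)^{\gamma'}W(y)$. Decomposing at the first visit to $H$ and using (3.4),
$$Q_{m,n}1(y)\le W(y)\Big[\Big(\frac mn\Big)^{\gamma'}+C\sum_{j=1}^k\Big(\frac m{n_{j-1}}\Big)^{\gamma'}\frac{a(n)}{a(n_j)}\Big]\le CW(y)\frac{a(n)}{a(m)} .$$

Now take $\rho=\delta_y$ in (3.2). The last bound and (3.4) give
$$\rho_j(H)\le CW(y)\frac{a(n_j)}{a(m)}\le CW(y)\Big(\frac n{n_j}\Big)^{\theta'}\frac{a(n)}{a(m)},$$
and summing proves (b) in this range. The cases $n<Lm$ and $m<m_0$ follow from the semigroup property, (3.4), and the bound $Q_{m,n}W\le(Q_{m,n}F)^s\le CW$. ∎

## 4. Proof of Theorem 4

Fix $\theta/\gamma<s<s'<1$, and put $W=F^s$, $W'=F^{s'}$ and $\kappa=1-s/s'$. Proposition 3.1 applies to both weights. In particular, $W$ is uniformly integrable under $(\bar\mu_n^x)_n$.

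### 4.1 Regular variation and the Yaglom limit

An *entrance law* is a family $(\eta_t)$ of nonzero finite measures on $K$, indexed by the positive rationals, with $\eta_tQ_{u/t}=\eta_u$ for $t<u$. Call it *tight* if, for each $u$, the probability measures
$$\pi_{t,u}(dy)=\frac{Q_{u/t}1(y)}{\eta_u(1)}\,\eta_t(dy),\qquad t\le u,$$
form a tight family in $K$.

**Lemma 4.1.** Any two tight entrance laws are proportional.

*Proof.* Say that two measures *overlap by* $c$ if they have a common minorant of mass $c$. We use the following observation. Suppose that $N(y,\cdot)$ and $N(y',\cdot)$ overlap by $c$ for all $y,y'\in B$, and let $\rho,\rho'$ be subprobability measures. Then $\rho N$ and $\rho'N$ overlap by $c\rho(B)\rho'(B)$. To see this, integrate $N(y,\cdot)\wedge N(y',\cdot)$ against $\rho\otimes\rho'$.

Put $v_k=Q_{2^k}1>0$, and define Markov kernels
$$N_k(y,dz)=Q_2(y,dz)\,v_{k-1}(z)/v_k(y).$$
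We claim that for each compact $H\subset K$, the measures $N_k(y,\cdot)$, $y\in H$, overlap pairwise by some $c_H>0$ independent of $k$.

Choose $R$ with $y\preceq Re$ on $H$, and let $U=Re+\Gamma$. For $y\in H$ and $z\in U$ we have $v_{k-1}(z)\ge v_k(z)\ge v_k(y)$. So $N_k(y,\cdot)\ge Q_2(y,\cdot\cap U)$. By Lemma 2.2(a,b), there is a small ball $B\subset U$ such that the measures $Q_{\sqrt2}(z,\cdot\cap U)$, $z\in B$, overlap pairwise by a positive constant. The same lemma gives $\inf_HQ_{\sqrt2}(\cdot,B)>0$. The observation proves the claim.

Let $\eta,\eta'$ be tight entrance laws. Fix $u$, and put $\pi_k=\pi_{u2^{-k},u}$, and likewise $\pi_k'$. Then $\pi_kN_k=\pi_{k-1}$ and $\pi'_kN_k=\pi'_{k-1}$. So the mass $\delta_k$ of $(\pi_k-\pi_k')^+$ increases to a limit δ.

Suppose that δ>0. By tightness, there is a compact $H$ to which both $(\pi_k-\pi_k')^+$ and $(\pi_k-\pi_k')^-$ give mass at least δ/4 for all large $k$. The claim and the observation then give
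$$\delta_{k-1}\le\delta_k-c_H\delta^2/16$$
for all large $k$, which is impossible. So $\pi_0=\pi_0'$, that is, $\eta_u$ and $\eta_u'$ are proportional. The entrance equation shows that the factor does not depend on $u$. ∎

Let $x\in K_+$. By Proposition 3.1(a), every sequence $n\to\infty$ has a subsequence along which $\mu^x_{\lfloor nt\rfloor}/a_x(n)$ converges weakly in $K$ to a nonzero measure $\eta_t$, for all rational $t>0$. By (2.2), η is an entrance law, and $\eta_1(1)=1$.

The measures $\bar\eta_t=\eta_t/\eta_t(1)$ lie in the closure of a tight family and satisfy $\bar\eta_t(W')\le C$. Proposition 3.1(b) gives $\pi_{t,u}\le CW\bar\eta_t$. By Hölder's inequality, $\pi_{t,u}(H^c)\le C\bar\eta_t(H^c)^\kappa$, so η is tight. By Lemma 4.1, η does not depend on the subsequence, on $x$, or on the process $S$ satisfying (L).

For rational $r>0$, the family $(\eta_{rt})_t$ is also a tight entrance law, so $\eta_{rt}=g(r)\eta_t$. The function $g$ is multiplicative and nonincreasing, hence a power. Thus $a_x$ is regularly varying, with an index independent of $S$. Taking $S=Z$ identifies this index as $-\theta$. This proves statement 1, and also
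$$\bar\mu_n^x\Rightarrow\varpi:=\eta_1 . \tag{4.1}$$
Since $\varpi=2^\theta\varpi Q_2$, the measure ϖ is absolutely continuous.

### 4.2 The harmonic function

The measures in (4.1) may be mutually singular. The next lemma, an instance of uniformity in weak convergence (cf. [6]), replaces convergence in total variation.

**Lemma 4.2.** Let $\rho_n\Rightarrow\rho\neq0$ be finite measures on $K$, with ρ absolutely continuous and $\sup_n\rho_n(W')<\infty$. Then $\rho_n(g)-\rho(g)\to0$ uniformly over increasing measurable $g$ with $0\le g\le W$.

*Proof.* We may assume that the measures are probabilities. By uniform integrability, we may replace $g$ by $g\wedge B$ for a fixed large $B$. Extend $g$ by zero outside $K$; it remains increasing.

Realize the convergence as $Y_n\to Y$ almost surely. On $\{|Y_n-Y|\le\varepsilon\}$,
$$g(Y-\varepsilon e)\le g(Y_n)\le g(Y+\varepsilon e).$$
As ε→0, the laws of $Y\pm\varepsilon e$ converge to ρ in total variation. ∎

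Put $g_{m,n}=\frac{a(m)}{a(n)}Q_{m,n}1$. These functions are increasing, are at most $CW$, and satisfy $\bar\mu_m^{x_0}(g_{m,n})=1$. For $x\in K_+$ let $r(n)=a_x(n)/a(n)$. By (4.1) and Lemma 4.2,
$$\frac{r(n)}{r(m)}=\bar\mu_m^x(g_{m,n})=\bar\mu_m^{x_0}(g_{m,n})+o(1)=1+o(1)$$
as $m\to\infty$, uniformly in $n\ge m$. So $\log r(n)$ is Cauchy, and $V(x)\in(0,\infty)$ exists. Off $K_+$ we have $V=0$, by Proposition 3.1(c).

Since $a(n-m)\sim a(n)$ for fixed $m$,
$$g_m(y):=a(m)V(b_my)=\lim_ng_{m,n}(y)\le CW(y). \tag{4.2}$$
For any $x\in K$, dominated convergence in $a_x(n)/a(n)=\mu_m^x(g_{m,n})/a(m)$ gives $V(x)=E_x[V(S_m);\tau>m]$. For a Lévy process, Fatou's lemma and the Markov property show that $t\mapsto E_x[V(S_t);\tau>t]$ is nonincreasing. It is therefore constant.

On $\mathcal F_t$, the density of $P_x(\cdot\mid\tau>n)$ converges pointwise to $1_{\{\tau>t\}}V(S_t)/V(x)$. Scheffé's lemma completes the proof of statement 2.

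### 4.3 The meander

Let $x\in K_+$, $m\le n$ and $E\in\mathcal F_m$. Proposition 3.1 and Hölder's inequality give
$$P_x(E\mid\tau>n)\le CE_x[W(S_m/b_m)1_E\mid\tau>m]\le CP_x(E\mid\tau>m)^\kappa. \tag{4.3}$$

Put $m_j=\lfloor m2^{-j}\rfloor$. For $m_j\ge1$, let $D_j$ be the supremum of $|S_t-S_{m_{j+1}}|$ over $t\in[m_{j+1},m_j]$. It is independent of $\mathcal F_{m_{j+1}}$, and $a_x(m_{j+1})\le Ca_x(m_j)$. So (4.3) and (2.1) give
$$P_x(D_j>ub_{m_j}\mid\tau>n)\le Cu^{-\kappa\alpha/2}.$$
Take $u=r2^{j/(2\alpha)}$ and sum over $j$. Potter's bounds give $\sum_j2^{j/(2\alpha)}b_{m_j}\le Cb_m$. Hence
$$P_x\Big(\sup_{t\le m}|S_t|>rb_m\ \Big|\ \tau>n\Big)\le Cr^{-\kappa\alpha/2},\qquad r\ge1,\ 1\le m\le n. \tag{4.4}$$

Work under $P_x(\cdot\mid\tau>n)$, and set $X^n_t=S_{nt}/b_n$ and $X_t^{n,\varepsilon}=S_{nt\vee\lfloor\varepsilon n\rfloor}/b_n$. By the Markov property, (4.1), statement 1 and Lemma 2.2(c), $X^{n,\varepsilon}$ converges in law. The limit is constant on $[0,\varepsilon]$, and its evolution from time ε has law
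$$\varepsilon^{-\theta}\int\varpi(dy)\,\mathbf P_{\varepsilon^{1/\alpha}y}(\ \cdot\ ;\tau>1-\varepsilon). \tag{4.5}$$

By (4.4), $\sup_t|X_t^n-X_t^{n,\varepsilon}|\to0$ in probability as $n\to\infty$ and then ε→0. So the laws of $X^n$ are Cauchy in the Prokhorov metric associated with the complete Skorokhod metric. Their limit $\mathbf m$ starts at $0$ and is described by (4.5) on each $[\varepsilon,1]$. This proves statement 3.

### 4.4 The conditioned process

First take $S=Z$. By scaling and statement 1, its function $V$ is homogeneous of degree αθ. Let $M$ be the multiple of this function with $\varpi(M)=1$. It is positive, increasing and at most $CW$.

Harmonicity gives $M(x)=n^\theta\,\mathbf P_x(\tau>n)\,\bar\mu_n^x(M)$, and $\bar\mu_n^x(M)\to1$ by Lemma 4.2. Thus $\mathbf P_x(\tau>t)\sim M(x)t^{-\theta}$. Consequently, for integers $T\to\infty$,
$$T^\theta Q_T(y,\cdot)\Rightarrow M(y)\varpi,\qquad T^\theta Q_TW'\le CW'. \tag{4.6}$$

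Return to a general $S$, and let $y_m\to y\in K$. For a fixed integer $T\ge2$, harmonicity, (2.2) and Lemma 4.2 give
$$g_m(y_m)=\frac{a(m)}{a(Tm)}Q_{m,Tm}g_{Tm}(y_m)=T^\theta Q_Tg_{Tm}(y)+o(1).$$
By (4.6) and Lemma 4.2, the difference $T^\theta Q_Tg_{Tm}(y)-M(y)\varpi(g_{Tm})$ tends to 0 as $T\to\infty$, uniformly in $m$. Also
$$\varpi(g_n)=\bar\mu_n^{x_0}(g_n)+o(1)=V(x_0)+o(1)=1+o(1).$$
Hence $g_m(y_m)\to M(y)$. It follows that $M$ is continuous and that $g_m\to M$ locally uniformly.

The law of $(X^n_t)_{t\le1}$ under $P_x^\uparrow$ has density
$$\frac{a_x(n)}{a(n)V(x)}\,g_n(X_1^n)$$
with respect to its law under $P_x(\cdot\mid\tau>n)$. These densities are uniformly integrable by (4.2). So the laws converge to $M(\omega_1)\,\mathbf m(d\omega)$.

Replacing $n$ by $Tn$ gives convergence on every interval $[0,T]$, and defines $\mathbf P_0^\uparrow$. By (4.5), this is the self-similar Markov process with the transitions of $\mathbf P^\uparrow$ for which $t^{-1/\alpha}Z_t$ has law $M(y)\varpi(dy)$. Statements 4 and 5 follow, and Theorem 4 is proved. ∎

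## 5. Proof of Theorem 1

**Part (a).** If α<2, then necessarily $p\le\alpha$, and we may decrease $p$ so that $\alpha\theta<p<\alpha$. Take $F(y)=(1+|y|)^p$. Ignoring the killing and using (2.1),
$$Q_{m,n}F(y)\le C+C(b_m/b_n)^p|y|^p .$$
Potter's bounds give (L) for any $\gamma\in(\theta,p/\alpha)$.

**Part (b).** Fix $0<p<\alpha$. We show that there is a compact $H_0\subset K$ such that, for all $x\in K$ with $|x|\le1$,
$$\mathbf E_x[\tau\wedge1]+\mathbf E_x\Big[\sup_{t\le1}(1+|Z_t|)^p;\tau>1\Big]\le C\,\mathbf P_x(\tau>1,Z_1\in H_0). \tag{5.1}$$

Let σ be the exit time from $\bar B(0,2)$, and put $G(x)=\mathbf E_x[\tau\wedge\sigma\wedge1]$. Since $\nu(K)>0$, by scaling there is $z\in\operatorname{supp}\nu$ with $|z|>5$ and $H_0:=\bar B(z,4)\subset K$.

At most one jump with value in $B(z,1)$ occurs by time $\tau\wedge\sigma\wedge1$, and it lands in $\bar B(z,3)$. By the compensation formula, such a jump occurs with probability $\nu(B(z,1))G(x)$. By Lemma 2.1, the process then has probability at least $c$ of moving less than 1 up to time 1. So $\mathbf P_x(\tau>1,Z_1\in H_0)\ge cG(x)$.

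Next take a smooth $f\ge0$ that vanishes on $\bar B(0,1)$ and equals $|y|^p$ for $|y|\ge2$. The generator applied to $f$ is bounded on $\bar B(0,2)$, because $p<\alpha$. Dynkin's formula, applied to cutoffs of $f$, gives
$$\mathbf E_x[|Z_\sigma|^p;\sigma\le\tau\wedge1]\le CG(x).$$
Also $\mathbf P_x(\tau\wedge\sigma>1)\le G(x)$. By the strong Markov property at σ, the left side of (5.1) is at most $CG(x)$. This proves (5.1).

Fix $x\in K$ with $|x|=1$, and let $\Phi(t)=\int_0^t\mathbf P_x(\tau>u)\,du$. By (5.1) and scaling, $\Phi(t)\le Ct\,\mathbf P_x(\tau>t)$ for $t\ge1$. Integrating this differential inequality gives $\Phi(t)\ge ct^{1/C}$. Hence $\mathbf P_x(\tau>t)\ge ct^{1/C-1}$, and θ<1.

**Part (c).** If θ<1, part (a) applies with any $p\in(\alpha\theta,\alpha)$.

Let θ≥1, and suppose for a contradiction that statement 1 holds for every walk attracted to $Z$. Let $S^{(1)}$ be $Z$ at integer times, and put $n_1=2$. For $i\ge2$, obtain $S^{(i)}$ from $S^{(i-1)}$ by adding to each step an independent *kick of type $i$*. This equals $\pm n_i^{1/\alpha}e$ with probability $p_i=2^{-i}/n_i$ each, and $0$ otherwise. The integers $n_i\ge n_{i-1}^3$, divisible by $i$, are chosen below. Let $S^{(\infty)}$ contain the kicks of all types.

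All these walks have $e\in K_+$. They are attracted to $Z$ with $b_n=n^{1/\alpha}$, because the kicks are symmetric and
$$n\sum_ip_i\min\{1,(n_i/n)^{2/\alpha}\}=\sum_i2^{-i}\min\{n/n_i,(n_i/n)^{2/\alpha-1}\}\to0 .$$

Let $u_i(n)$ be the survival probability of $S^{(i)}$ from $e$, and put
$$\Delta_i=p_i\sum_{0\le k<n_i}u_{i-1}(k).$$
By assumption, $u_{i-1}$ is regularly varying with index at most $-1$. So Karamata's theorem gives $nu_{i-1}(n)=o(\sum_{k<n}u_{i-1}(k))$. Using this and Lemma 2.2(c), choose $n_i$ so large that:

- $u_{i-1}(n_i/i)\le\Delta_i$;
- started at $n_i^{1/\alpha}e$, the walk $S^{(i-1)}$ stays in Γ for $n_i$ steps with probability at least $c_0:=\frac12\mathbf P_e(Z_t\in\Gamma\text{ for all }t\le1)$.

Decomposing at the first nonzero kick of type $i$ gives
$$u_i(n_i/i)\le u_{i-1}(n_i/i)+2\Delta_i\le3\Delta_i .$$
For a lower bound, require exactly one such kick by time $n_i$, with positive sign, at step $k+1$. This has probability at least $p_i/2$. Since $K+\Gamma\subset K$, summing over $k$ gives $u_i(n_i)\ge c_0\Delta_i/2$.

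A nonzero kick of type greater than $i$ occurs by time $n_i$ with probability at most $2p_i/n_i=o(\Delta_i)$. So $u_\infty(n_i/i)/u_\infty(n_i)$ stays bounded as $i\to\infty$. This contradicts regular variation with negative index. ∎

## 6. Proof of Theorem 2

For $0<p<\alpha$ put
$$F_{d,p}(y)=\prod_{i=1}^d(1+|y_i|)^p .$$
We prove by induction on $d$ that, for some $\gamma>\theta_d$, condition (L) holds with $F=F_{d,p}$ for all $p$ close enough to α.

Note that $F_{d,p}^s=F_{d,sp}$. So once (L) is known in dimension $d$, Proposition 3.1(b), statement 1 and Potter's bounds give
$$Q_{m,n}F_{d,p}\le C(m/n)^{\theta_d-\varepsilon}F_{d,p} \tag{6.1}$$
for every ε>0 and all $p$ close to α.

For one particle there is no killing, and (6.1) and (4.4) follow from (2.1). This starts the induction. Assume the result for $d-1$ particles.

### 6.1 The strict inequality $\theta_d<\theta_{d-1}+1$

One way to survive until time $T$ is for the top particle to jump out of the way early on. This costs $T^{-1}T^{-\theta_{d-1}}$. We exhibit of order $\log T$ disjoint strategies of this cost. Scaling then turns the logarithmic gain into a strict inequality of exponents.

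By the reflection $x\mapsto(-x_d,\dots,-x_1)$, we may assume that the coordinates of $Z$ have positive jumps. Write $Z=(Z',\zeta)$, where $Z'$ consists of the lower $d-1$ particles, started at a fixed $y\in K_{d-1}$. Let $T=2^N$ and $2\le k\le N/2$.

Let $E_k$ be the event that:

- $Z'$ stays ordered until time $T$;
- all gaps between consecutive coordinates of $Z'_T$ are at least $\delta T^{1/\alpha}$;
- $\sup_{t\le m}|Z_t'|\le Bm^{1/\alpha}$ for each $m\in\{1,2^k,T\}$.

By statement 5, (4.1) and (4.4) for $d-1$ particles, we can fix $\delta\le1$ small and $B\ge1$ large so that
$$\mathbf P(E_k)\ge cT^{-\theta_{d-1}}$$
for all large $N$, uniformly in $k$. We also require $\mathbf P(\sup_{t\le1}|\zeta_t-\zeta_0|\le B/4)\ge1/2$. Start ζ at $2B$.

Call a time interval of length $t$ *quiet* if ζ stays within $Bt^{1/\alpha}/4$ of its value at the start of the interval. This has probability at least 1/2.

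For $u\ge t$, call the interval a *$u$-jump* if it becomes quiet after deleting one jump with size in $[3Bu^{1/\alpha},4Bu^{1/\alpha}]$. This has probability at least $ct/u$. Indeed, jumps of these sizes form a Poisson process with rate proportional to $1/u$. The independent remainder is quiet with probability at least 1/2, because a quiet path has no such jump.

Let $G_k$ be the event that

- $[0,1]$ is a $2^k$-jump and $[1,2^{k-1}]$ is quiet;
- $[2^{k-1},2^k]$ is a $T$-jump and $[2^k,T]$ is quiet.

Then $\mathbf P(G_k)\ge c\,2^{-k}\cdot2^k/T=c/T$. On $G_k$ we have
$$\zeta>B\ \text{ on }[0,1],\qquad \zeta>B2^{k/\alpha}\ \text{ on }[1,2^k],\qquad \zeta>2BT^{1/\alpha}\ \text{ on }[2^k,T],$$
and $\zeta\le7B2^{k/\alpha}$ on $[0,2^{k-1}]$. For large $N$, the last two bounds show that the events $G_k$ are disjoint.

On $E_k\cap G_k$, all $d$ particles stay ordered until $T$, and all final gaps are at least $\delta T^{1/\alpha}$. By independence, starting from $x=(y,2B)$ this outcome has probability at least
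$$q_N:=cNT^{-\theta_{d-1}-1}.$$

Let $R$ be the largest gap of $x$, and put $\Lambda=T(\delta/R)^\alpha$. The final gaps dominate those of $\Lambda^{1/\alpha}x$. By monotonicity in the gaps and scaling, the strategy can be repeated, which gives $\mathbf P_x(\tau>T\Lambda^{j-1})\ge q_N^j$ for all $j\ge1$.

For large $N$ we have $\Lambda>1$ and $q_N\Lambda^{\theta_{d-1}+1}>1$. Therefore
$$\theta_d\le\frac{\log(1/q_N)}{\log\Lambda}<\theta_{d-1}+1 .$$

### 6.2 The Lyapunov condition

If all $|y_i|\le b_n/b_m$, then $Q_{m,n}F_{d,p}(y)\le C$, by independence and (2.1).

Otherwise choose $i$ with $|y_i|>b_n/b_m$. Survival implies that the other $d-1$ particles stay ordered, and they are independent of particle $i$. Ignoring the constraints on particle $i$, its factor has expectation at most $C(b_m/b_n)^p|y_i|^p$. Apply (6.1) to the other particles and use Potter's bounds. This gives
$$Q_{m,n}F_{d,p}(y)\le C(m/n)^{\theta_{d-1}+p/\alpha-2\varepsilon}F_{d,p}(y).$$

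By Section 6.1 we can fix $\gamma\in(\theta_d,\theta_{d-1}+1)$. The exponent above exceeds γ when $p$ is close to α and ε is small. This proves (L) and completes the induction. Theorem 4 gives the cone limit theorem.

### 6.3 The limit $\theta_d/d\to1$

Section 6.1 gives $\theta_d<d-1$ for $d\ge2$. For the lower bound, fix $p<\alpha$ and $T\ge2$. Put $A_p=2^p\,\mathbf E_0(1+|Z_1^1|)^p$, where $Z^1$ is the first coordinate.

We bound $Q_TF_{d,p}(y)$ by splitting the particles into independent singletons and pairs, and keeping only the constraints within pairs.

- A particle with $|y_i|>T^{1/\alpha}$ contributes at most $A_pT^{-p/\alpha}(1+|y_i|)^p$.
- Any other single particle contributes at most $A_p$.
- Two particles in $[-T^{1/\alpha},T^{1/\alpha}]$ at distance at most δ contribute at most $T^{-2p/\alpha}$, if $\delta=\delta(p,T)$ is small enough.

The last bound follows by dominated convergence. The difference of the two particles is symmetric stable and immediately goes below its starting point, so the probability of staying ordered tends to 0 with δ.

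Cover $[-T^{1/\alpha},T^{1/\alpha}]$ by $N_0$ disjoint intervals of length at most δ, and pair the particles within each interval. At most $N_0$ of them remain unpaired, and $N_0$ does not depend on $d$. Hence
$$Q_TF_{d,p}\le A_p^d\,T^{-(d-N_0)p/\alpha}F_{d,p}.$$
Iterating this inequality gives
$$\theta_d\ge(d-N_0)\frac p\alpha-d\,\frac{\log A_p}{\log T}.$$
Divide by $d$, and let $d\to\infty$, then $T\to\infty$, then $p\uparrow\alpha$. ∎

## 7. Proof of Theorem 3

In both cases $Z$ satisfies (L). We keep the notation $W,W'$ of Section 4.

**Lemma 7.1.** Let $x_k\in K$. Suppose that under the laws $\mathbf P_{x_k}(\cdot\mid\tau>1)$:

- $\sup_{t\le1}|Z_t|$ is tight;
- $W'(Z_1)$ has bounded expectation;
- $Z_1$ lies in a fixed compact subset of $K$ with probability bounded below.

Let $n_k\to\infty$ be integers. Then $n_k^\theta\,\mathbf P_{x_k}(\tau>n_k)/M(x_k)\to1$. Under $\mathbf P_{x_k}(\cdot\mid\tau>n_k)$, the path $(n_k^{-1/\alpha}Z_{n_kt})_{t\le1}$ converges in law to $\mathbf m$, and $W'$ of its endpoint has bounded expectation.

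*Proof.* Put $\rho_k=\mathbf P_{x_k}(\tau>2,\ Z_2\in\cdot\mid\tau>1)$. These measures have uniformly bounded densities, and $\sup_k\rho_k(W')<\infty$. Harmonicity and the third hypothesis give
$$\rho_k(M)=\frac{M(x_k)}{\mathbf P_{x_k}(\tau>1)}=\mathbf E_{x_k}[M(Z_1)\mid\tau>1]\ge c .$$

For bounded continuous Ψ on $D[0,1]$, set
$$\psi_n(y)=n^\theta\,\mathbf E_y[\Psi(n^{-1/\alpha}Z_{n\cdot});\tau>n].$$
By Theorem 4 and Proposition 3.1(b), $\psi_n\to\mathbf m(\Psi)M$ pointwise and $|\psi_n|\le CW$. Use dominated convergence on bounded sets and uniform integrability outside them. This yields
$$\rho_k(\psi_{n_k-2})/\rho_k(M)\to\mathbf m(\Psi).$$
Taking Ψ=1 gives the first assertion. General Ψ gives convergence of the path after time 2.

As in (4.3), for $E\in\mathcal F_2$ we have
$$\mathbf P_{x_k}(E\mid\tau>n_k)\le C\,\mathbf P_{x_k}(E\mid\tau>1)^\kappa.$$
So the initial piece of the path vanishes after rescaling. Since the meander starts continuously from $0$, this piece does not affect the limit. The moment bound follows from (4.6). ∎

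Given $y_k\to0$ in $K$, it now suffices to find integers $n_k\to\infty$ such that the lemma applies to $x_k=n_k^{1/\alpha}y_k$. Scaling then gives the first two assertions of Theorem 3. The third follows by weighting with the uniformly integrable variable $M(Z_1)$, as in Section 4.4.

**The case $\nu(K)>0$.** Take $n_k=\lfloor|y_k|^{-\alpha}\rfloor$. Then $|x_k|\le1$, and (5.1) gives all three hypotheses.

**The Weyl chamber.** Both survival and $M$ are invariant under translation along $(1,\dots,1)$. So we may assume that the lowest particle starts at 0.

We show by induction on $d$ that, uniformly in $x\in K_d$, the laws $\mathbf P_x(\cdot\mid\tau>1)$ have the following properties.

- (U1) $\sup_{t\le1}|Z_t-x|$ is tight.
- (U2) For each $p<\alpha$, $F_{d,p}(Z_1-x)$ has bounded expectation.
- (U3) For some $c>0$, all gaps of $Z_1$ exceed $c$ with probability at least $c$.

They are immediate for $d=1$.

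First suppose that $x_d-x_1\ge D$, with $D$ large. Split the particles into two blocks at the largest gap, which is at least $D/d$. Let $\mathbf P'$ be the product of the two conditioned block laws.

By induction, under $\mathbf P'$ all internal gaps at time 1 exceed $c$ with probability at least $c^2$. If $D$ is large enough, no particle moves more than $D/(3d)$ with probability at least $1-c^2/2$. On the latter event the blocks stay at least $D/(3d)$ apart. Therefore
$$\mathbf P_x(\cdot\mid\tau>1)=\mathbf P'(\cdot\mid\tau>1)\le2\mathbf P',$$
and (U1)–(U3) follow for such $x$.

Now take any sequence $y_k\in K_d$ with diameters $\ell_k<D$. Put $n_k=\lceil(D/\ell_k)^\alpha\rceil$ and $x_k=n_k^{1/\alpha}y_k$. The points $x_k$ are bounded and have diameter at least $D$. By the case just treated, they satisfy the hypotheses of Lemma 7.1. Passing to a subsequence, there are two possibilities.

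- If $n_k\to\infty$, the lemma and scaling give (U1)–(U3) along $y_k$. Here $W'=F_{d,ps'}$, and $ps'$ can be taken arbitrarily close to α.
- If $n_k$ is bounded, use Lemma 2.2. Under $\mathbf P_{x_k}(\cdot\mid\tau>1)$, survival until $n_k$ with all final gaps above 1 has probability bounded below. Then (U1)–(U3) along $y_k$ follow from the same properties at $x_k$, by independence of increments and scaling.

This completes the induction. If $y_k\to0$, then $n_k\to\infty$, so Lemma 7.1 applies as required. ∎
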